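\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\te}{\theta}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title[Long-Range Order in Malthusian Flocks]{Mixing, Symmetry Breaking and Long-Range Order in Two-Dimensional Malthusian Flocks}
\author{Claude}
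\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the stochastic equation for the direction of motion in a planar flock of constant density, known as a Malthusian flock. The equation is local and rotation invariant, and its linearization has no ordered state. We prove that, for every noise strength and every viscosity, it has polarized steady states with true long-range order once the speed is large enough. The same holds at any speed if the noise is weak. The proof rests on a nonlinear mixing estimate for many solutions driven by a common noise. This confirms, in the defect-free setting, the prediction that self-propulsion overcomes the Mermin--Wagner obstruction.
\end{abstract}
\maketitle

\section{Introduction}
Herds of animals, sheets of migrating cells and motile colloids can move coherently over distances far larger than the range of their interactions, even when they are confined to a plane. A planar magnet in equilibrium cannot order in this way, by the Mermin--Wagner theorem \cite{MW}, and neither can an equilibrium model of flocking \cite{Tas}. The simulations of Vicsek et al.\ \cite{Vic} indicated that self-propelled agents escape this obstruction. Toner and Tu \cite{TT} attributed the effect to the transport of the direction field by itself. Our purpose is to prove that this mechanism produces order in the simplest hydrodynamic theory of flocks.

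That theory is due to Toner \cite{Ton}. It describes \emph{Malthusian flocks}, in which birth and death keep the density constant. The only slow variable is the angle $\te(t,x)\in\R$ of the velocity, and it solves
\begin{align}\label{eq}
\pa_t\te+\lambda\,\bp(\te)\cdot\na\te=\nu\Delta\te+\sigma\,\rho*\xi,\qquad \bp(\te):=(\cos\te,\sin\te),\quad x\in\R^2.
\end{align}
See \cite[Eq.~(7)]{CS24} and \cite[Eq.~(III.6)]{Chen}. The speed is $\lambda>0$, the viscosity $\nu>0$ measures the alignment, and $\sigma>0$ is the noise strength. The field $\xi$ is a space-time white noise. It is convolved in space with a radial function $\rho\in C_c^\infty(\R^2)$, which provides the short-distance cutoff. The case of interest is $\int\rho\neq0$, in which arbitrarily long waves are forced. The equation is invariant in law when the plane and the angle are rotated together, and the question is whether this symmetry is broken.

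So far the question has been studied by renormalization group methods and by simulation. Long-range order is predicted in \cite{Ton,CS24,CS26}. The authors of \cite{Chen} dispute the proposed exponents, but regard order as highly plausible. Recent computations \cite{JE,SP} indicate that order is lost when the noise is strong and the speed is small, and in \cite{GP} its fate is left undetermined.

The rigorous results concern different settings. For mean-field kinetic models, the ordering transition is established in \cite{FL,GH}. For the Malthusian Toner--Tu system without noise, the ordered states are stable under small localized perturbations \cite{ACIT}. Equation \eqref{eq} is also a randomly forced scalar conservation law, because
\[
\bp(\te)\cdot\na\te=\na\cdot F(\te),\qquad F(\te):=(\sin\te,-\cos\te).
\]
Steady states of such equations have been constructed on the torus \cite{DV} and on the line \cite{DGR,DDGLR}, for forces that conserve the mean. We know of no earlier proof that \eqref{eq} is ordered at any positive noise strength.

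As for a magnet, we detect symmetry breaking by selecting a direction $a\in\R$ with a weak external field, which is then removed. We use the mass term that also serves as the infrared regulator in \cite{CS26}:
\begin{align}\label{pin}
\pa_t\te^a+\lambda\,\bp(\te^a)\cdot\na\te^a=\nu\Delta\te^a-\ep(\te^a-a)+\sigma\,\rho*\xi,\qquad \ep>0.
\end{align}
This equation has a canonical solution that is stationary in space and time (Lemma \ref{lem:pin}). We call it the \emph{pinned solution}. By symmetry,
\[
\E\,\bp(\te^a)=m_\ep\,\bp(a)
\]
for a number $m_\ep\in[-1,1]$, the \emph{polarization}.

To see the difficulty, replace $\bp(\te^a)$ by $\bp(a)$ in \eqref{pin}. The solution becomes Gaussian, and
\[
m_\ep=\exp\Big\{-\frac{\sigma^2}{16\pi^2}\int_{\R^2}\frac{|\wh\rho(k)|^2}{\nu|k|^2+\ep}\,dk\Big\}\longrightarrow0\qquad\text{as }\ep\to0,
\]
whenever $\int\rho\ne0$. Order therefore cannot be obtained by perturbing the linear theory. The stabilizing effect that we use is \emph{mixing}: transport in many different directions destroys spatial patterns. Its quantitative form is the decay of the Bessel function,
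\begin{align}\label{bessel}
\Big|\frac1{2\pi}\int_0^{2\pi}e^{ir\cos a}\,da\Big|=|\mathsf J_0(r)|\le\min\{1,Cr^{-1/2}\}.
\end{align}
The same stationary phase effect underlies the mixing estimates for kinetic models of active matter in \cite{AO,CDG,GH}. In those models all directions are present at each point, whereas a solution of \eqref{eq} has only one. We supply the other directions by running many solutions with the same noise.

The results are stated in terms of two dimensionless numbers,
\[
T:=\frac{\sigma^2\|\rho\|_{L^1}^2}{\nu},\qquad \kappa:=\frac{\sigma\nu^{1/2}\|\rho\|_{L^2}}{\lambda}.
\]
The first plays the role of a temperature. The second compares the noise with the self-propulsion.

\begin{theorem}[Spontaneous Polarization]\label{thm1}
There is a universal constant $c_0>0$ with the following property. For every $T_0>0$ there is $C_0=C_0(T_0)$ such that, if $T\le T_0$, then
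\begin{align}\label{main}
m_\ep\ge1-C_0\kappa^{c_0},\qquad\forall\ep>0.
\end{align}
\end{theorem}

\begin{remark}
The temperature need not be small. The proof gives $c_0=2/5001$, and we have not tried to optimize this value.
\end{remark}

Since \eqref{main} is uniform in $\ep$, the field can be switched off. By a \emph{steady state} of \eqref{eq} we mean a white noise $\xi$ and a continuous random function $\te$ on $\R\times\R^2$ with three properties. First, \eqref{eq} holds in the sense of distributions. Second, the law of $(\bp(\te),\xi)$ is invariant under translations of space and time. Third, for every $s$, the noise after time $s$ is independent of $(\bp(\te),\xi)$ before time $s$.

\begin{theorem}[Ordered Steady States]\label{thm2}
Let $T\le T_0$. For every $a\in\R$, equation \eqref{eq} has a steady state with the following properties.

\noindent{\bf a) Symmetry breaking:} $\E\,\bp(\te(t,x))=m\,\bp(a)$, where $m\ge1-C_0\kappa^{c_0}$.

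\noindent{\bf b) Long-range order:} For all $(t,x)$ and $(s,y)$,
\[
\E\big[\bp(\te(t,x))\cdot\bp(\te(s,y))\big]\ge1-4C_0\kappa^{c_0}.
\]
\end{theorem}

The number $T$ does not depend on $\lambda$, so we obtain order in two regimes.

\begin{cor}
Fix $\rho$. Equation \eqref{eq} has a circle of polarized steady states with long-range order
\begin{itemize}
\item for every $\sigma,\nu>0$, if $\lambda$ is large enough;
\item for every $\lambda,\nu>0$, if $\sigma$ is small enough.
\end{itemize}
\end{cor}

\begin{remark}
The angle in \eqref{eq} is real valued, so there are no topological defects. This is the setting of \cite{CS24,Chen,JE,CS26}. When defects are allowed, simulations suggest that the ordered phase is only metastable \cite{BCS}. We make no claim about that model, about scaling exponents, or about convergence to the steady states from given initial data.
\end{remark}

Let us outline the proof of Theorem \ref{thm1}. Solutions driven by the same noise rarely cross, so the gaps between them are almost conserved. This part uses the entropies of Kruzhkov \cite{Kru} and the kinetic variable of \cite{LPT}, with stationary solutions in place of constants as in \cite{Rez,Dal,DGR}. Next, a fluctuation of wavelength $\ell$ is almost unaffected by the noise of the last $\ell^{3/2}$ units of time. By resampling the older noise and rotating at random, we can thus make many independent copies of the fluctuation coexist. The estimate \eqref{bessel} shows that a gap can carry all these copies only by staying in a small region, which lowers its mean speed. In a well polarized flock there is little speed to be lost, and this bounds the fluctuations at all scales together. Modes that oscillate in time but hardly vary in space are treated separately, by orthogonality.

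Section \ref{sec:mix} contains the proof of Theorem \ref{thm1}, and Section \ref{sec:steady} that of Theorem \ref{thm2}. The pinned solutions are studied in Appendix \ref{app:pin}, and their crossings in Appendix \ref{app:cross}.

\medskip\noindent
{\bf Notation:} The constants $C,c>0$ depend only on $T_0$. We write $\T=\R/2\pi\mathbb Z$ and $z=(t,x)$, with dual variable $\zeta=(\omega,k)$. The operators $\na$ and $\Delta$ act in $x$, and $\mathsf R_a$ is the rotation by the angle $a$. For a random variable, $\|X\|:=(\E|X|^2)^{1/2}$. The noise before time $s$ generates the $\sigma$-field $\cF_s$. The solutions that we compare are always jointly homogeneous in $x$, so divergences have mean zero. The spectral projection of a homogeneous field onto $|k|\le1/L$ is denoted by $\Pi_L$. It is orthogonal for $\|\cdot\|$ and commutes with $\E[\,\cdot\,|\cF_s]$.

\section{Nonlinear Mixing and Spontaneous Polarization}\label{sec:mix}

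\begin{proof}[Proof of Theorem \ref{thm1}]
We run a bootstrap argument in $\ep$, which is set up in Step \# 1. Steps \# 2--4 treat the modes that vary in space, Step \# 5 treats the remaining modes, and Step \# 6 closes the argument.

\medskip\noindent{\bf Step \# 1: General setup.}
We measure length in units of $\nu/\lambda$ and time in units of $\nu/\lambda^2$, and absorb the constants into $\rho$. This leaves $T$ and $\kappa$ unchanged. From now on, including in the appendices,
\begin{align}\label{norm}
\lambda=\nu=\sigma=1,\qquad\|\rho\|_{L^1}^2\le T_0,\qquad\|\rho\|_{L^2}=\kappa.
\end{align}
Since $m_\ep\geq-1$, we may assume that $\kappa\le1$. Set
\[
m:=m_\ep,\qquad\eta:=1-m=\tfrac12\|\bp(\te^a)-\bp(a)\|^2 .
\]
We will find a small $\eta_0=\eta_0(T_0)$ such that, for $\ep\le1$, the hypothesis
\begin{align}\label{hyp}
0<\eta\le\eta_0
\end{align}
implies the conclusion
\begin{align}\label{con}
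\eta\le C\kappa^{2/5001}.
\end{align}
This is enough. By Lemma \ref{lem:pin}, $\eta$ is continuous in $\ep$, and $\eta\le\kappa^2/4$ for $\ep\ge1$. If $\kappa$ is small in terms of $T_0$, then $\eta$ can never reach $\eta_0$, and \eqref{main} follows. For the other values of $\kappa$ we enlarge $C_0$.

We need some vocabulary. A \emph{replica branched at time $s$} is the family of pinned solutions $(\wt\te^a)_{a\in\R}$ driven by a noise that equals $\xi$ after time $s$ and is an independent copy of $\xi$ before. An \emph{arc} consists of two members $\te^a\le\te^b$ of one family, original or replica, with $a<b<a+2\pi$. We identify it with the indicator $\chi(z,v)$ of the set of $v\in\T$ that lie in $(\te^a(z),\te^b(z))$ modulo $2\pi$. Its \emph{flux} is
\begin{align}\label{flux}
\int_\T\chi\,\bp(v)\,dv=F(\te^b)-F(\te^a),\quad\text{with mean}\quad 2m\sin\Big(\frac{b-a}2\Big)\bp\Big(\frac{a+b}2\Big).
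\end{align}
The \emph{standard partition of order $n$} consists of the $n$ arcs of the original family with endpoints $\te^{2\pi i/n}$, $0\le i\le n$. They tile $\T$ at every point $z$.

A \emph{filter at scale $\ell\ge1$} is a space-time kernel $K$ with $\int|K|(1+|t|/\ell)\,dz\le C$ whose symbol $\wh K$ is smooth, even in $\omega$, radial in $k$, valued in $[0,1]$ and supported in $\{1/(2\ell)\le|\zeta|\le2/\ell\}$. If $Y$ is a flux, then $K*Y$ has mean zero, is bounded by $C$, and has Lipschitz constant at most $C/\ell$.

The appendices provide two facts.

\smallskip\noindent{\bf (I)} \emph{Long waves are created by old noise} (Lemma \ref{lem:young}). Let $Y$ be the flux of an arc of the original family, and let $K$ be a filter at scale $\ell$. Then
\begin{align}
\big\|K*Y(t,x)-\E[K*Y(t,x)\,|\,\cF_s]\big\|&\le C\ell^{-1/4}&&\text{if }t-s\le2\ell^{3/2},\label{old}\\
\|\Pi_{\ell/2}(Y-\E Y)\|&\le C\ell^{-1/4}&&\text{if }\ep\ge\ell^{-3/2}.\label{mass}
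\end{align}

\noindent{\bf (II)} \emph{Gaps are almost conserved} (Lemma \ref{lem:class}). Given arcs $\chi_1,\dots,\chi_M$, define the density and the flux of the \emph{class} $I\in\{0,1\}^M$ by
\[
(w_I,J_I):=\int_\T\mathbf 1_{\{(\chi_1,\dots,\chi_M)=I\}}\,\big(1,\bp(v)\big)\,dv .
\]
Note that $|J_I|\le w_I$ and $\sum_Iw_I=2\pi$. Assume \eqref{hyp}, and let $1\le\tau\le1/\ep$. Suppose that the noises of all the arcs coincide on a time interval $\cI$ of length at most $\tau$. Then the distributions
\[
\cD_I:=(\pa_t-\Delta)(\mathbf 1_\cI w_I)+\na\cdot(\mathbf 1_\cI J_I)
\]
are measures, and
\begin{align}\label{defect}
\E\sum_I|\cD_I|\big(\R\times(0,1)^2\big)\le CM^2\tau^{1/5}.
\end{align}

\smallskip
Now put $\alpha:=2\pi/3$. Let $\chi$ be the arc $(\te^0,\te^\alpha)$ and $Y$ its flux. Let $\Sigma$ be the spectral measure of $Y$, defined by
\[
\E\big[(Y(z)-\E Y)\cdot(Y(0)-\E Y)\big]=\int e^{i\zeta\cdot z}\,d\Sigma(\zeta).
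\]
Its total mass is $\Var Y\le8\eta$. We aim to improve this bound to a superlinear one.

Fix a smooth nonincreasing function $\psi$ on $[0,\infty)$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $j_0$ be the first integer with $2^{j_0}\ge\eta^{-2500}$. For $j\ge j_0$ put
\begin{gather*}
\ell_j:=2^j,\qquad\tau_j:=\ell_j^{3/2},\qquad\psi_j(\zeta):=\psi(\ell_j|\zeta|)-\psi(2\ell_j|\zeta|),\\
e_j:=\int\psi_j\,d\Sigma,\qquad\beta_j:=\sup_{i\ge j}2^{j-i}e_i^2 .
\end{gather*}
Indices with $\beta_j=0$ carry no mass and are ignored. Since $\sum e_j\le8\eta$,
\begin{align}\label{beta}
\beta_j\ge e_j^2,\qquad\beta_j/\ell_j\text{ is nonincreasing},\qquad\sum_j\beta_j\le C\eta^2 .
\end{align}
We split each $\psi_j$ into a fast and a slow part,
\[
\wh K^{\rm f}_j(\zeta):=\psi_j(\zeta)\,\psi(\ell_j|k|/\beta_j),\qquad\wh K_j^{\rm s}:=\psi_j-\wh K_j^{\rm f}.
\]
Both $K_j^{\rm f}$ and $K_j^{\rm s}$ are filters at scale $\ell_j$. We will prove that
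\begin{align}\label{goal}
\sum_{j\ge j_0}\int\wh K_j^{\rm s}\,d\Sigma\le C\eta^{3/2},\qquad\sum_{j\ge j_0}\int\wh K_j^{\rm f}\,d\Sigma\le C\eta^{3/2}.
\end{align}

\medskip\noindent{\bf Step \# 2: Slow modes and the mean speed.}
Let $b_j:=(\int\wh K_j^{\rm s}d\Sigma)^{1/2}$. Fix $0<\delta\le(8\eta_0)^{1/2}$. Suppose that the indices $j_1<\dots<j_n$, with $1\le n\le\delta^{-2}$, satisfy
\begin{align}\label{family}
b_{j_r}\ge\delta,\qquad\ell_{j_r}\ge\delta^{-2500},\qquad\ell_{j_{r+1}}\ge\delta^{-14}\ell_{j_r}.
\end{align}
We claim that
\begin{align}\label{count}
n\delta\le C\eta .
\end{align}
Observe that $\ep\le1/\tau_{j_r}$ for every $r$. Otherwise \eqref{mass} would give $b_{j_r}\le C\ell_{j_r}^{-1/4}<\delta$.

For each $r$ we build a \emph{generation} of $N:=\lceil\delta^{-234}\rceil$ arcs. Choose a phase $U_r$ uniformly in $[0,\tau_{j_r}]$ and angles $a_{r,1},\dots,a_{r,N}$ uniformly in $[0,2\pi]$, all independently. At each \emph{restart time} $s\in U_r+\tau_{j_r}\mathbb Z$, take $N$ new replicas branched at $s$, with independent pasts. Until the next restart, the $i$-th arc of the generation is the arc $(\wt\te^{a_{r,i}},\wt\te^{a_{r,i}+\alpha})$ of the $i$-th replica. Because the phases are uniform, all these arcs are jointly stationary in space and time.

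For $1\le r\le n+1$, let \emph{system $r$} consist of the generations $r,\dots,n$ and the standard partition of order $\lceil1/\delta\rceil$. It has $M\le C\delta^{-236}$ arcs. Fix a smooth radial probability density $\varphi$ on $\R^3$, supported in the ball of radius $1/4$, and let $\varphi_L:=L^{-3}\varphi(\cdot/L)$. The \emph{mean speed} of system $r$ at scale $L$ is
\[
\cS_r(L):=\sum_I\E|\varphi_L*J_I|,
\]
where $I$ runs over the classes of the system. Set $\ell_{j_{n+1}}:=\delta^{-14}\ell_{j_n}$. In the next two steps we prove that
\begin{align}\label{loss}
\cS_r(\ell_{j_r})\ge\cS_{r+1}(\ell_{j_{r+1}})+\frac\delta4-C\delta^2,\qquad1\le r\le n .
\end{align}
We have $\cS_1\le2\pi$. By \eqref{flux} and Jensen's inequality, $\cS_{n+1}\ge2\pi(1-\eta)-C\delta^2$. Summing \eqref{loss} over $r$ therefore gives \eqref{count}, provided that $\eta_0$ is small.

Let us deduce the first estimate in \eqref{goal}. Since $C\eta/\delta<\lfloor\delta^{-2}\rfloor$, the bound \eqref{count} holds for every family that satisfies \eqref{family}, whatever its size. Hence the number of indices with $b_j\ge\delta$ and $\ell_j\ge\delta^{-2500}$ is at most $C(\eta/\delta)\log(1/\delta)$, and it is zero if $\delta>C\eta$. We group the indices with $b_j>2\ell_j^{-1/2500}$ according to the dyadic number $\delta$ for which $\delta\le b_j<2\delta$. This gives
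\[
\sum_{j\ge j_0}b_j^2\le C\ell_{j_0}^{-1/1250}+C\sum_{\text{dyadic }\delta\le C\eta}\eta\,\delta\log\frac1\delta\le C\eta^2\log\frac1\eta\le C\eta^{3/2}.
\]

\medskip\noindent{\bf Step \# 3: The mixing estimate.}
Fix $r\le n$, and write $\ell,\tau,b,K$ for $\ell_{j_r},\tau_{j_r},b_{j_r},K^{\rm s}_{j_r}$. Let $Q\subset\R^3$ be the closed ball of radius $R:=\delta^{-12}\ell$ about the origin.

Let $Y_i$ be the flux of the $i$-th arc of generation $r$, computed for all times from the replica that is in use at time $0$. Put $\phi_i:=K*Y_i$. Given the phases, $Y_i$ has the law of $\mathsf R_aY(t,\mathsf R_{-a}x)$ with $a$ uniform. Therefore
\[
\Gamma(z,z'):=\E[\phi_i(z)\cdot\phi_i(z')]=\int\wh K^2\,e^{i\omega(t-t')}\,\mathsf J_0(|k||x-x'|)\,d\Sigma .
\]
On the support of $\wh K$ we have $|k|\ge\beta_{j_r}/\ell\ge\delta^4/\ell$, by \eqref{beta}. So \eqref{bessel} gives
\begin{align}\label{Gamma}
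|\Gamma(z,z')|\le b^2\min\big\{1,\,C\delta^4R^{1/2}|x-x'|^{-1/2}\big\}.
\end{align}

Consider the empirical covariance $\Gamma_N(z,z'):=N^{-1}\sum_i\phi_i(z)\cdot\phi_i(z')$. Condition on the phases, and let $z\in Q$. By \eqref{old}, $\phi_i(z)$ is within $C\ell^{-1/4}$ in norm of its conditional expectation given $a_{r,i}$ and the past of the $i$-th replica. These conditional expectations are bounded and independent. Hence
\[
\E|\Gamma_N(z,z')-\Gamma(z,z')|\le C(N^{-1/2}+\ell^{-1/4})\le C\delta^{117},\qquad z,z'\in Q.
\]
Let $\mathcal A$ be the event that $|\Gamma_N-\Gamma|\le\delta^6$ on $Q\times Q$ and that generation $r$ has no restart in $[-R,R]$. The function $\Gamma_N-\Gamma$ has Lipschitz constant $C/\ell$, and $Q\times Q$ has a net of mesh $c\delta^6\ell$ with $C\delta^{-108}$ points. By Markov's inequality,
\begin{align}\label{bad}
\mathbb P(\mathcal A^c)\le C\delta^{117-6-108}+2R/\tau\le C\delta^3 .
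\end{align}

For a class $I$ of system $r$, let $I_1,\dots,I_N$ be its coordinates in generation $r$. For a unit vector $e\in\R^2$ and $|y|\le R$, define
\[
\Phi_I(z):=\frac1{2bN}\sum_{i=1}^NI_i\,\phi_i(z),\qquad g_{I,e}(y):=\max\{|\Phi_I(t,x)|:(t,x)\in Q,\ e\cdot x=y\}.
\]
The mixing estimate says that, on $\mathcal A$, for all $I$ and $e$,
\begin{align}\label{mixing}
g_{I,e}\le1,\qquad\int_{-R}^Rg_{I,e}(y)\,dy\le C\delta^2R .
\end{align}
The first bound follows from $|\Phi_I(z)|^2\le\Gamma_N(z,z)/(4b^2)$. For the second, choose measurably a point $z(y)$ at which the maximum is attained. The spatial components of $z(y)$ and $z(y')$ are at least $|y-y'|$ apart. For any measurable signs $\varsigma(y)=\pm1$, the Cauchy--Schwarz inequality in $i$ and \eqref{Gamma} give
\begin{align*}
\Big|\int_{-R}^R\varsigma(y)\Phi_I(z(y))\,dy\Big|^2
&\le\frac1{4b^2N}\sum_i\Big|\int_{-R}^R\varsigma(y)\phi_i(z(y))\,dy\Big|^2\\
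&\le\frac1{4b^2}\iint|\Gamma_N(z(y),z(y'))|\,dy\,dy'\le C\delta^4R^2 .
\end{align*}
Taking for $\varsigma$ the sign of each of the two components of $\Phi_I(z(y))$ proves \eqref{mixing}.

\medskip\noindent{\bf Step \# 4: The loss of speed \eqref{loss}.}
Put $\bar w_I:=\varphi_\ell*w_I$, $\bar J_I:=\varphi_\ell*J_I$ and
\[
d_I:=(\pa_t-\Delta)\bar w_I+\na\cdot\bar J_I .
\]
The restart times of system $r$ cut the time axis into intervals of length at most $\tau$. There are at most $C/\tau$ of them per unit time on average. We condition on the phases and the angles, and apply \eqref{defect} on each interval. By stationarity and \eqref{family},
\begin{align}\label{dI}
R\,\E\sum_I|d_I|\le CRM^2\tau^{-4/5}\le C\delta^{-484}\ell^{-1/5}\le C .
\end{align}

Let $e_I$ be a unit vector in the direction of $\int\varphi_R\bar J_I\,dz$. Write $g_I:=g_{I,e_I}$ and
\[
G_I(x):=\int_{-R}^{e_I\cdot x}g_I(y)\,dy .
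\]
We work on $\mathcal A$. In $Q$ we have $|\Phi_I|\le g_I(e_I\cdot x)\le1$, and therefore
\begin{align}\label{point}
|\bar J_I|=g_I|\bar J_I|+(1-g_I)|\bar J_I|\ge\Phi_I\cdot\bar J_I+e_I\cdot\bar J_I-\na G_I\cdot\bar J_I .
\end{align}
We integrate this against $\varphi_R$ and sum over $I$.

The last term is small because $G_I$ does not depend on time. Indeed, integration by parts gives
\[
\int\varphi_R\na G_I\cdot\bar J_I\,dz=-\int G_I\big(\na\varphi_R\cdot\bar J_I+\pa_t\varphi_R\,\bar w_I+\varphi_R\Delta\bar w_I+\varphi_Rd_I\big)\,dz .
\]
We have $|G_I|\le C\delta^2R$ by \eqref{mixing}, and $\sum_I|\Delta\bar w_I|\le C\ell^{-2}\le C/R$. Together with \eqref{dI}, this yields
\[
\E\Big[\mathbf 1_{\mathcal A}\sum_I\Big|\int\varphi_R\na G_I\cdot\bar J_I\,dz\Big|\Big]\le C\delta^2 .
\]

For the first term in \eqref{point}, note that $\sum_II_iJ_I=Y_i$ in $Q$ on the event $\mathcal A$. Hence, on the support of $\varphi_R$,
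\[
\sum_I\Phi_I\cdot\bar J_I=\frac1{2bN}\sum_{i=1}^N\phi_i\cdot(\varphi_\ell*Y_i).
\]
The right side is defined on the whole probability space and is bounded by $C/\delta$. Since $\wh\varphi_\ell\ge1/2$ on the support of $\wh K$, its mean is $(2b)^{-1}\int\wh K\wh\varphi_\ell\,d\Sigma\ge b/4$. By \eqref{bad}, its integral over $\mathcal A$ is at least $\delta/4-C\delta^2$.

On $\mathcal A^c$ we simply use $\int\varphi_R|\bar J_I|\ge|\int\varphi_R\bar J_I|$. Altogether,
\[
\cS_r(\ell)\ge\sum_I\E|\varphi_R*\varphi_\ell*J_I|+\frac\delta4-C\delta^2 .
\]
Let $\ell':=\ell_{j_{r+1}}$. By stationarity, a further convolution with $\varphi_{\ell'}$ does not increase the sum on the right. Moreover,
\[
\|\varphi_{\ell'}*\varphi_R*\varphi_\ell-\varphi_{\ell'}\|_{L^1}\le CR/\ell'\le C\delta^2.
\]
The sum is therefore at least $\cS_r(\ell')-C\delta^2$. Finally, $\cS_r(\ell')\ge\cS_{r+1}(\ell')$, because each class of system $r+1$ is a union of classes of system $r$. This proves \eqref{loss}.

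\medskip\noindent{\bf Step \# 5: Fast modes.}
We now put $\phi_j:=K_j^{\rm f}*Y$ and $V_j:=\E[\phi_j\cdot Y]=\int\wh K_j^{\rm f}d\Sigma$. By \eqref{mass}, the indices with $\ep\ge1/\tau_j$ contribute at most $C\ell_{j_0}^{-1/2}\le C\eta^2$ to $\sum V_j$. It is thus enough to bound $V:=\sum_{j\in\mathcal J}V_j$, where $\mathcal J$ is a finite set of indices that are congruent modulo $5$ and satisfy $\ep\le1/\tau_j$. Since $0\le\sum\wh K_j^{\rm f}\le1$, we have $\|\phi_j\|^2\le V_j$, and every partial sum of the $\phi_j$ has norm at most $C$.

Let $U$ be uniform in $[0,1]$ and independent of $\xi$. Let $\mathcal G_j$ be generated by $U$ and the noise after time $-U\tau_j$. These $\sigma$-fields increase with $j$. With all fields evaluated at $z=0$, define
\[
h_j(v):=\E[\chi(v)\phi_j\,|\,\mathcal G_j],\qquad h:=\sum_{j\in\mathcal J}h_j,\qquad\langle g,g'\rangle:=\E\int_\T g(v)\cdot g'(v)\,dv .
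\]
Then $V=\langle h,\bp\rangle$. We show that the $h_j$ are small and almost orthogonal.

Let $\chi_0$ be the indicator of $(0,\alpha)\subset\T$. An arc whose endpoints are close to $0$ and $\alpha$ on the circle is close to $\chi_0$. Hence
\[
\E\int_\T|\chi-\chi_0|^2dv\le C\,\E\big(|\bp(\te^0)-\bp(0)|+|\bp(\te^\alpha)-\bp(\alpha)|\big)\le C\eta^{1/2}.
\]
By \eqref{old}, $\phi_j$ is within $C\ell_j^{-1/4}$ of $\phi_j^\circ:=\E[\phi_j|\cF_{-\tau_j}]$. This variable has mean zero and is independent of $\mathcal G_j$, so $\E[\chi\phi_j^\circ|\mathcal G_j]=\E[(\chi-\chi_0)\phi_j^\circ|\mathcal G_j]$. The conditional Cauchy--Schwarz inequality now gives
\begin{align}\label{hj}
\langle h_j,h_j\rangle\le C\eta^{1/2}V_j+C\ell_j^{-1/2}.
\end{align}

Next, let $\chi'$ be any arc of the original family. Let $\phi'$ be either a constant unit vector or the sum of the $\phi_i$ over $i\in\mathcal J$, $i>j$. We claim that
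\begin{align}\label{orth}
|\langle h_j,\chi'\phi'\rangle|\le C\big(\beta_j+\ell_j^{-1/10}\big).
\end{align}
Write $\ell,\tau,\beta$ for $\ell_j,\tau_j,\beta_j$. Conditioning on $\mathcal G_j$ amounts to resampling the noise before time $-U\tau$. After a shift in time,
\[
\langle h_j,\chi'\phi'\rangle=\frac1\tau\int_\R\E[q\,w](t,0)\,dt,\qquad q:=\wt\phi_j\cdot\phi',\qquad w:=\mathbf 1_{[0,\tau]}\int_\T\wt\chi\chi'\,dv,
\]
where the tilde refers to a replica branched at time $0$. The function $w$ is the density of a class. By (II), $(\pa_t-\Delta)w+\na\cdot J=\cD$ with $|J|\le w$, and $\cD$ obeys \eqref{defect} with $M=2$.

The function $q$ is bounded, and $\|q\|\le C$. By \eqref{beta} and the spacing of $\mathcal J$, its Fourier transform is supported in the set
\[
\{1/(8\ell)\le|\omega|\le3/\ell,\ |k|\le4\beta/\ell\}.
\]
By rescaling a fixed product cutoff that vanishes near $\omega=0$, we find an even kernel $\Lambda=\pa_t\Lambda_1$ whose symbol equals $1$ on this set, with
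\[
\|\Lambda\|_{L^1}\le C,\qquad\|\Lambda_1\|_{L^1}\le C\ell,\qquad\|\na\Lambda_1\|_{L^1}+\|\Delta\Lambda_1\|_{L^1}\le C\beta .
\]
Since $q=\Lambda*q$, we may replace $w$ in the integral by
\[
\Lambda*w=\Lambda_1*\cD+\Delta\Lambda_1*w-\na\cdot(\Lambda_1*J).
\]
The last two terms are bounded by a deterministic function of $t$ with integral at most $C\beta\tau$. By the same identity, $\Lambda_1*\cD$ is bounded by a deterministic function of $t$ with integral at most $C\tau$. On the other hand, $\int\E|\Lambda_1*\cD|\,dt\le C\ell\tau^{1/5}$. Interpolating, we obtain
\[
\int_\R\|\Lambda_1*\cD\|\,dt\le C(\ell\tau^{6/5})^{1/2}=C\tau\ell^{-1/10},
\]
and \eqref{orth} follows.

If $i>j$, then $h_j$ is $\mathcal G_i$-measurable, so $\langle h_j,h_i\rangle=\langle h_j,\chi\phi_i\rangle$. A single application of \eqref{orth} therefore controls $\sum_{i>j}\langle h_j,h_i\rangle$. Since $\sum_j(\beta_j+\ell_j^{-1/10})\le C\eta^2$, we conclude from \eqref{hj} that
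\[
\langle h,h\rangle\le C\eta^{1/2}V+C\eta^2 .
\]

Finally, take the standard partition $\chi_1,\dots,\chi_n$ of order $n=\lceil\eta^{-1/2}\rceil$. Let $a_i$ be the midpoint of the two pinning angles of $\chi_i$, and put $\mathbf P:=\sum_i\chi_i\,\bp(a_i)$. By \eqref{flux} and \eqref{orth},
\[
\langle\bp-\mathbf P,\bp-\mathbf P\rangle=4\pi-4nm\sin\frac\pi n\le C\eta,\qquad|\langle h,\mathbf P\rangle|\le Cn\eta^2\le C\eta^{3/2}.
\]
Hence
\[
V=\langle h,\bp-\mathbf P\rangle+\langle h,\mathbf P\rangle\le C\eta^{1/2}\big(\eta^{1/2}V+\eta^2\big)^{1/2}+C\eta^{3/2}.
\]
It follows that $V\le C\eta^{3/2}$, which completes the proof of \eqref{goal}.

\medskip\noindent{\bf Step \# 6: Conclusion.}
The measure $\Sigma$ has no atom at the origin, by \eqref{young} with $\tau=\infty$ and $L\to\infty$. For the high frequencies, \eqref{incr} gives
\[
\Sigma\big(|\zeta|\ge1/\ell_{j_0}\big)\le C\sup_{|z|\le\ell_{j_0}}\|Y(z)-Y(0)\|^2\le C\kappa^2\ell_{j_0}^2 .
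\]
Adding \eqref{goal}, we obtain
\begin{align}\label{varY}
\Var Y\le C\eta^{3/2}+C\kappa^2\eta^{-5000}.
\end{align}

It remains to recover $\eta$ from $\Var Y$. Let $\mathbf n_i:=\bp(\te^{i\alpha})$ for $i=0,1,2$, and let $\bar{\mathbf n}$ be the average of these three vectors. Write
\[
\mathbf n_i=m\,\bp(i\alpha)+\bar{\mathbf n}+\mathbf r_i .
\]
By rotation invariance, each difference $\mathbf n_i-\mathbf n_{i'}$ with $i\neq i'$ has variance $\Var Y$. So the $\mathbf r_i$ are bounded and centered, and $\|\mathbf r_i\|^2\le\Var Y$. Since $|\mathbf n_i|=1$,
\[
m^2+|\bar{\mathbf n}|^2+2m\,\bar{\mathbf n}\cdot\bp(i\alpha)=1+O(|\mathbf r_i|).
\]
Subtracting the average over $i$, and using $m\ge1/2$, we get $|\bar{\mathbf n}|\le C\sum_i|\mathbf r_i|$. Therefore
\[
\eta\le1-m^2=\Var\mathbf n_0\le C\Var Y .
\]
If $\eta_0$ is small, the first term in \eqref{varY} can be absorbed. This leaves $\eta^{5001}\le C\kappa^2$, which is \eqref{con}.
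\end{proof}

\section{Construction of the Ordered Steady States}\label{sec:steady}

\begin{proof}[Proof of Theorem \ref{thm2}]
We keep the normalization \eqref{norm}. Let $f:=\te^a-a$ and $\ep\le1$. Subtract from $\te^a$ the multiple of $2\pi$ that brings its value at the origin into $[0,2\pi)$, and call the result $\te_\ep$.

\medskip\noindent{\bf Step \# 1: Compactness.}
Fix $n\ge1$ and $s=-n-1$. For $|t|\le n$,
\[
f(t)=e^{(t-s)(\Delta-\ep)}f(s)-\int_s^te^{(t-r)(\Delta-\ep)}\na\cdot F(\te^a(r))\,dr+\int_s^te^{(t-r)(\Delta-\ep)}\rho*\xi(dr).
\]
By \eqref{energy}, every space-time derivative of positive order of the first term is bounded in $\|\cdot\|$, uniformly in $\ep$. By the Sobolev embedding, the local Lipschitz constants of this term are tight. The second term is uniformly H\"older continuous, since $|F|=1$. The third term is Gaussian, and it is tight by Kolmogorov's criterion. Hence the laws of $\te_\ep$ are tight in $C(\R^3)$.

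\medskip\noindent{\bf Step \# 2: Passage to the limit.}
Along a sequence $\ep\to0$, the pair $(\te_\ep,\xi)$ converges in law to a pair $(\te,\xi)$, and $m_\ep$ converges to some $m$. By \eqref{energy}, $\|\ep f\|\le\ep^{1/2}\kappa\to0$, so the limit solves \eqref{eq}. Translation invariance and the independence of the future noise are preserved under convergence in law. Thus $(\te,\xi)$ is a steady state, and a) follows from Theorem \ref{thm1}. For b), we use $\|\bp(\te)-\bp(a)\|^2=2(1-m)$ to get
\[
\E[\bp(\te(z))\cdot\bp(\te(z'))]=1-\tfrac12\|\bp(\te(z))-\bp(\te(z'))\|^2\ge1-4(1-m).\qedhere
\]
\end{proof}

\appendix
\section{The Pinned Solutions}\label{app:pin}
Let $Z(t):=\int_{-\infty}^te^{(t-s)(\Delta-\ep)}\rho*\xi(ds)$. This stationary Gaussian field is smooth in $x$ and continuous in $t$. We look for solutions of \eqref{pin} in the form
\begin{align}\label{mild}
\te^a=a+Z+u^a,\qquad u^a(t)=-\int_{-\infty}^te^{(t-s)(\Delta-\ep)}\na\cdot F(\te^a(s))\,ds .
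\end{align}

\begin{lem}\label{lem:pin}
For $\ep>0$ and $a\in\R$, equation \eqref{mild} has a unique solution that is jointly homogeneous with $\xi$. It is an adapted functional of $\xi$ that commutes with translations of space and time. The field $f:=\te^a-a$ and the polarization have the following properties.

\noindent{\bf a)} $\te^a\le\te^b$ for $a\le b$, and $\te^{a+2\pi}=\te^a+2\pi$.

\noindent{\bf b)} The families $(\te^{a+b}(t,x))_a$ and $(\te^a(t,\mathsf R_{-b}x)+b)_a$ have the same law. Moreover, $\E f=\E\sin f=0$.

\noindent{\bf c)} The function $\ep\mapsto m_\ep$ is continuous, and
\begin{gather}
\|\na f\|^2+\ep\|f\|^2=\kappa^2/2,\label{energy}\\
\|f(z)-f(0)\|\le C\kappa\big(|z|^{1/2}+|z|\big).\label{incr}
\end{gather}
\end{lem}

\begin{proof}
First replace the lower limit in \eqref{mild} by $-n$. Since $F$ is bounded and Lipschitz, Picard iteration gives a unique bounded continuous solution $u^a$. It is bounded by $C\ep^{-1/2}$, and it is H\"older continuous uniformly in $n$. By interior parabolic estimates, it is smooth in $x$ and $C^1$ in $t$, and its derivatives have finite moments of all orders.

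The difference $W$ of two solutions with the same noise and pinning angles $a,b$ solves
\[
\pa_tW+\na\cdot(\mathbf bW)=\Delta W-\ep W+\ep(a-b),\qquad|\mathbf b|\le1 .
\]
This equation preserves positivity when $a\ge b$. When $a=b$, Kato's inequality and homogeneity give $\E|W(t)|\le e^{-\ep(t-s)}\E|W(s)|$. Hence the approximations converge locally uniformly as $n\to\infty$, almost surely, and the limit is the unique solution of \eqref{mild}. This also proves a). Part b) follows from uniqueness, because \eqref{pin} is covariant under rotations and under the reflection $\te\mapsto-\te(t,x_1,-x_2)$.

The identity \eqref{energy} follows from It\^o's formula for $f^2$, since $f\,\bp(\te^a)\cdot\na f$ is a divergence. It bounds the spatial increments. For the increments in time, we apply Duhamel's formula on $[0,t]$. The three terms are bounded by
\[
\|(e^{t(\Delta-\ep)}-1)f\|\le t^{1/2}(\|\na f\|^2+\ep\|f\|^2)^{1/2},\qquad t\|\na f\|,\qquad\kappa t^{1/2},
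\]
and \eqref{incr} follows. Finally, let $f'$ correspond to a second value $\ep'$, with the same noise. Kato's inequality and stationarity give $\ep\,\E|f-f'|\le|\ep-\ep'|\,\|f'\|$. So $m_\ep$ is continuous.
\end{proof}

We recall the Gaussian Poincar\'e inequality \cite[Chapter 5]{Bog}. If a functional $X$ of a white noise is Lipschitz along $L^2$ shifts of the noise, with derivative $DX$, then $\Var X\le\E\|DX\|_{L^2}^2$.

\begin{lem}[Effect of Recent Noise]\label{lem:young}
Let $G:\R\to\R$ be smooth with $|G'|\le1$. For $L>0$ and $0<\tau\le\infty$,
\begin{align}\label{young}
\big\|\Pi_L\big(G(\te^a(t))-\E[G(\te^a(t))\,|\,\cF_{t-\tau}]\big)\big\|^2\le C\,\frac{\min\{\tau,1/\ep\}}{L^2}.
\end{align}
Consequently, \eqref{old} and \eqref{mass} hold.
\end{lem}

\begin{proof}
The case $\tau=\infty$ follows by a limit, so let $\tau$ be finite. Let $g$ be the centered Gaussian density on $\R^2$ with covariance $L^2\mathrm{Id}$. Since $\wh g\ge c$ on $|k|\le1/L$, it is enough to bound the expected variance, given $\cF_{t-\tau}$, of
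\[
X:=\int g(x)G(\te^a(t,x))\,dx .
\]
The Picard iteration shows that $X$ is Lipschitz and differentiable along shifts $h\in L^2([t-\tau,t]\times\R^2)$ of the noise. The first variation $W$ of $\te^a$ solves
\[
\pa_tW+\na\cdot(\bp(\te^a)W)=\Delta W-\ep W+\rho*h .
\]
Let $\pi(s,y;t,x)$ be the transition density of the diffusion with generator $\Delta+\bp(\te^a)\cdot\na$. Then
\[
DX(s,\cdot)=e^{-\ep(t-s)}\rho*g_s,\qquad g_s(y):=\int\pi(s,y;t,x)\,g(x)\,G'(\te^a(t,x))\,dx .
\]
Since $\int\pi\,dx=1$, we have $|g_s|\le CL^{-2}$. By homogeneity, $\E\pi$ depends on $x$ and $y$ only through $x-y$. Hence $\int\E\pi\,dy=1$ as well, and $\E\|g_s\|_{L^1}\le1$. It follows that $\E\|\rho*g_s\|_{L^2}^2\le CT_0L^{-2}$. The Poincar\'e inequality now gives \eqref{young}.

The case $\tau=\infty$ yields \eqref{mass}. For \eqref{old}, we note that $K*Y=K*\Pi_{\ell/2}Y$. By Minkowski's inequality, the left side of \eqref{old} is at most
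\[
C\ell^{-1}\int|K(t',x')|\,\big(2\ell^{3/2}+|t'|\big)^{1/2}\,dt'dx'\le C\ell^{-1/4}.\qedhere
\]
\end{proof}

\section{The Crossing Estimates}\label{app:cross}
In this appendix we prove (II). We assume that $\ep,\kappa\le1$. Two solutions must cross on the circle if their difference winds, so we need to control the roughness of the angle. Define
\[
A:=\max\Big\{1,\ \sup_{L\ge1}L^{-1/9}\|(1-\Pi_L)f\|\Big\},
\]
which is finite by \eqref{energy}. A dyadic decomposition gives the first of the following bounds. The second follows from \eqref{young} with $\tau=\infty$ and $L=\ep^{-1/2}$:
\begin{align}\label{Acons}
\|\na\Pi_Lf\|\le CAL^{-8/9}\quad(L\ge1),\qquad\|f\|\le CA\ep^{-1/18}.
\end{align}

Fix an even smooth probability density $\varrho$ supported in $[-1,1]$. For $0<\gamma\le1$, let $\varrho_\gamma:=\gamma^{-1}\varrho(\cdot/\gamma)$, and let $q_\gamma$ be the $2\pi$-periodization of $\varrho_\gamma*\varrho_\gamma$. Let $B$ be the periodic function of mean zero with $B''=q_\gamma-1/2\pi$. Then $|B|+|B'|\le C$ uniformly in $\gamma$. We use the entropy
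\[
H(W):=\frac{W^2}{4\pi}+B(W),\qquad H''=q_\gamma .
\]

Let $\te=a+f$ and $\te'=a'+f'$ be pinned solutions whose noises coincide on a time interval $\cI$. Put
\[
W:=\te-\te',\qquad\mathbf F:=F(\te)-F(\te'),\qquad\mu:=q_\gamma(W)|\na W|^2 .
\]
We call $\mu$ the \emph{crossing rate}. On $\cI$ the noise cancels from the equation for $W$, and the chain rule gives
\begin{align}\label{pair}
(\pa_t-\Delta)H(W)+\na\cdot\big(H'(W)\mathbf F\big)=-\mu+q_\gamma(W)\,\mathbf F\cdot\na W-\ep H'(W)(f-f').
\end{align}
Since $|\mathbf F|\le2\gamma$ wherever $q_\gamma(W)\ne0$, we have
\begin{align}\label{cross}
|q_\gamma(W)\,\mathbf F\cdot\na W|\le\mu/2+C\gamma .
\end{align}

\begin{lem}[Crossing Rate]\label{lem:rate}
For every $L\ge1$,
\[
\int_\cI\E\mu\,dt\le CA^2L^{2/9}+C|\cI|\big(AL^{-8/9}+A\ep^{17/18}+\gamma\big).
\]
\end{lem}

\begin{proof}
Consider
\[
\mathcal E(t):=\E H(W)-\frac1{4\pi}\|\Pi_LW\|^2=\frac1{4\pi}\|(1-\Pi_L)W\|^2+\E B(W).
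\]
We have $|\mathcal E|\le CA^2L^{2/9}$. The equation for $W$ gives
\[
\frac12\frac d{dt}\|\Pi_LW\|^2=\E[\na\Pi_LW\cdot\mathbf F]-\|\na\Pi_LW\|^2-\ep\,\E[\Pi_LW\,(f-f')].
\]
We combine this with \eqref{pair} and \eqref{cross}. Since $\|\na W\|\le2$, and $f-f'$ differs from $W$ by a constant,
\[
\mathcal E'\le-\tfrac12\E\mu+C\gamma+C\|\na\Pi_LW\|-\frac\ep{2\pi}\|(1-\Pi_L)W\|^2+C\ep\|f\| .
\]
It remains to integrate over $\cI$ and use \eqref{Acons}.
\end{proof}

\begin{lem}[Roughness]\label{lem:rough}
If \eqref{hyp} holds with $\eta_0$ small enough, then $A\le C$.
\end{lem}

\begin{proof}
Fix $\ell\ge1$. Let $P$ be a smooth radial Fourier cutoff in $x$, with values in $[0,1]$, that equals $1$ for $1/(2\ell)\le|k|\le1/\ell$ and is supported in $1/(4\ell)\le|k|\le2/\ell$. We claim that
\begin{align}\label{band}
\|Pf\|^2\le C\big(\eta A^2+A^{10/9}\big)\ell^{2/9}.
\end{align}
Summing over dyadic $\ell$, and using $\|(1-\Pi_1)f\|\le1$, we then get $A^2\le C\eta A^2+CA^{10/9}$. This proves the lemma.

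Put $\tau:=A\ell^{20/9}$. If $\ep\ge1/\tau$, then \eqref{band} follows from \eqref{young}. So we assume that $\ep\le1/\tau$.

\medskip\noindent{\bf Step \# 1: An equation for the gradient.}
Let $\te:=\te^0$ and $\Theta(t):=\E[\te(t)|\cF_0]$ for $0\le t\le\tau$. By \eqref{young} and the definition of $A$,
\begin{align}\label{Theta}
\|P(\te-\Theta)\|^2\le CA\ell^{2/9},\qquad\|\te-\Theta\|\le CA\ell^{1/9}.
\end{align}
Take a replica branched at time $0$; it is independent of $\cF_0$. For $a\in\{0,\pi/2\}$, put
\[
\wt\te_\pm:=\wt\te^{a\pm\pi/2},\qquad\wt w:=\wt\te_+-\wt\te_-\in[0,2\pi],\qquad\wt Y:=F(\wt\te_+)-F(\wt\te_-).
\]
Then $\E\wt w=\pi$ and $\E\wt Y=2m\,\bp(a)$. Since $|\wt w-\pi|\le\frac\pi2|\bp(\wt\te_+)+\bp(\wt\te_-)|$, both $\wt w$ and $\wt Y$ have variance at most $C\eta$.

We write \eqref{pair} for $W_\pm:=\te-\wt\te_\pm$, with $\gamma=1/\tau$, and subtract the two identities. The density and the flux that result are
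\begin{align*}
2\pi\big(H(W_-)-H(W_+)\big)&=\te\,\wt w+O(1)+(\cdots),\\
2\pi\big(H'(W_-)\mathbf F_--H'(W_+)\mathbf F_+\big)&=\te\,\wt Y+O(1)+(\cdots).
\end{align*}
Here $(\cdots)$ stands for terms that involve the replica alone. We now condition on $\cF_0$, which turns these terms into constants. Moreover,
\[
\E[\te\wt w\,|\,\cF_0]=\pi\Theta+\E[(\te-\Theta)(\wt w-\pi)\,|\,\cF_0].
\]
By independence and the conditional Cauchy--Schwarz inequality, the last term has norm at most $C\eta^{1/2}\|\te-\Theta\|$. The same argument applies to $\te\wt Y$. Finally,
\[
(\pa_t-\Delta)\Theta=-\na\cdot\E[F(\te)|\cF_0]-\ep\Theta.
\]
Collecting these facts and using \eqref{Theta}, we find that
\begin{gather}
2m\,\bp(a)\cdot\na\Theta=(\pa_t-\Delta)R_0+\na\cdot R_1+R_2,\label{grad}\\
\|R_0\|+\|R_1\|\le\mathfrak r:=C\big(1+\eta^{1/2}A\ell^{1/9}\big).\nonumber
\end{gather}
The term $R_2$ comes from the right side of \eqref{pair} and from $\ep\Theta$. By \eqref{Acons}, \eqref{cross} and Lemma \ref{lem:rate} with $L=\ell^2$,
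\[
\frac1\tau\int_0^\tau\E|R_2|\,dt\le CA\ell^{-16/9}+CA^2\tau^{-8/9}\le CA^{10/9}\ell^{-16/9}.
\]

\medskip\noindent{\bf Step \# 2: The test function.}
Let $\bar u:=\E[u^0|\cF_0]$, with $u^0$ as in \eqref{mild}. Then
\[
\|P(\Theta-\bar u)\|^2\le\|PZ\|^2\le C\int_{1/(4\ell)\le|k|\le2/\ell}\frac{|\wh\rho(k)|^2}{|k|^2}\,dk\le C .
\]
Put $\Psi:=-\bp(a)\cdot\na\Delta^{-1}P^2\bar u$. The kernel of $\na^2\Delta^{-1}P^2e^{s\Delta}$ has $L^1$ norm at most $Ce^{-cs/\ell^2}$. Since $|F|=1$ and $\ep\le\ell^{-2}$, formula \eqref{mild} gives the pointwise bounds
\[
|\Psi|\le C\ell^2,\qquad|\Delta\Psi|+|\pa_t\Psi|\le C .
\]
In addition, $\|\na\Psi\|\le\|P\bar u\|$. We multiply \eqref{grad} by $\Psi$, take expectations, average over $[0,\tau]$ and sum over the two values of $a$. After integration by parts, the boundary terms in time are at most $C\mathfrak r\ell^2/\tau\le C\mathfrak r$. Thus
\[
\frac{2m}\tau\int_0^\tau\E[P\bar u\,P\Theta]\,dt\le C\mathfrak r\Big(1+\frac1\tau\int_0^\tau\|P\bar u\|\,dt\Big)+CA^{10/9}\ell^{2/9}.
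\]
As $m\ge1/2$, it follows that $\tau^{-1}\int_0^\tau\|P\Theta\|^2dt\le C\mathfrak r^2+CA^{10/9}\ell^{2/9}$. Together with \eqref{Theta} and the stationarity of $\te$, this proves \eqref{band}.
\end{proof}

\begin{lem}[Conservation of Classes]\label{lem:class}
Statement {\rm(II)} holds.
\end{lem}

\begin{proof}
We first regard the classes as functions of the endpoints. For $y\in\R^{2M}$ and $v\in\T$, define $\mathbf c(y,v)\in\{0,1\}^M$ by
\[
\mathbf c_i(y,v):=\Big\lfloor\frac{v-y_{2i-1}}{2\pi}\Big\rfloor-\Big\lfloor\frac{v-y_{2i}}{2\pi}\Big\rfloor\pmod 2 .
\]
Let $\vartheta=(\vartheta_1,\dots,\vartheta_{2M})$ list the endpoints of the arcs, and let $f_i$ be the deviation of $\vartheta_i$ from its pinning angle. Then $\mathbf c(\vartheta,v)=(\chi_1,\dots,\chi_M)$ for almost every $v$. Given a function $\mathsf s:\{0,1\}^M\to[-1,1]$, set
\[
(w,J)(y):=\int_\T\mathsf s(\mathbf c(y,v))\,\big(1,\bp(v)\big)\,dv .
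\]
These functions are Lipschitz. Away from the hyperplanes $y_i-y_j\in2\pi\mathbb Z$,
\[
\pa_iw=\mathsf s(\mathbf c(y,y_i-0))-\mathsf s(\mathbf c(y,y_i+0)),\qquad\pa_iJ=\bp(y_i)\,\pa_iw .
\]
In particular $|\pa_iw|\le2$. As a function of $y_j$, $j\ne i$, the derivative $\pa_iw$ is constant except for jumps on $y_i+2\pi\mathbb Z$. Furthermore, $w$ is unchanged when all the $y_i$ are shifted by the same amount.

Let $w^\gamma$ and $J^\gamma$ be obtained by convolving with $\varrho_\gamma$ in each variable. The preceding facts give
\[
\sum_i\pa_iw^\gamma=0,\qquad|\pa_iJ^\gamma-\bp(y_i)\pa_iw^\gamma|\le2\gamma,\qquad|\pa_i\pa_jw^\gamma|\le4q_\gamma(y_i-y_j)\quad(i\ne j).
\]
By the first relation, $w^\gamma(\vartheta)$ depends only on the differences $\vartheta_i-\vartheta_j$, from which the noise cancels. The chain rule on $\cI$ then gives
\begin{align*}
(\pa_t-\Delta)w^\gamma(\vartheta)+\na\cdot J^\gamma(\vartheta)
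&=\sum_{i<j}\pa_i\pa_jw^\gamma\,|\na(\vartheta_i-\vartheta_j)|^2\\
&\quad+\sum_i\big(\pa_iJ^\gamma-\bp(\vartheta_i)\pa_iw^\gamma\big)\cdot\na\vartheta_i-\ep\sum_i\pa_iw^\gamma\,f_i .
\end{align*}
If $\mu_{ij}$ is the crossing rate of $\vartheta_i$ and $\vartheta_j$, then the right side is at most
\begin{align}\label{major}
4\sum_{i<j}\mu_{ij}+2\sum_i\big(\gamma|\na\vartheta_i|+\ep|f_i|\big).
\end{align}
This bound does not depend on $\mathsf s$, while the left side is linear in $\mathsf s$. Maximizing over $\mathsf s$ at each point, we see that \eqref{major} bounds
\[
\sum_I\big|(\pa_t-\Delta)w_I^\gamma+\na\cdot J_I^\gamma\big|,
\]
where $w_I^\gamma$ and $J_I^\gamma$ correspond to $\mathsf s=\mathbf 1_{\{I\}}$.

Let $\gamma\le1/\tau$. We apply Lemma \ref{lem:rough}, the bound \eqref{Acons}, and Lemma \ref{lem:rate} with $L=\tau^{9/10}$. They show that the mean of \eqref{major}, integrated over $\cI$, is at most $CM^2\tau^{1/5}$. The two endpoints of $\cI$ add at most $4\pi$ per unit area. As $\gamma\to0$, the functions $w_I^\gamma$ and $J_I^\gamma$ converge uniformly to $w_I$ and $J_I$. The lower semicontinuity of the total variation and Fatou's lemma give \eqref{defect}.
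\end{proof}

\end{document}
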